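# On the non-commutative Iwasawa main conjecture and $p$-adic Artin $L$-functions over a CM field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hara and Ochiai constructed $p$-adic Artin $L$-functions over a CM field $F$ when $F$ and the representation are unramified at $p$ and the representation cuts out a CM field. Their proof of integrality assumes the abelian main conjecture. We remove all these hypotheses. More generally, for every CM field and every odd ordinary prime, we prove the main conjecture of non-commutative Iwasawa theory: the Selmer complex over any finitely ramified $p$-adic Lie extension is presented by one matrix whose determinants interpolate the Artin twists of critical Hecke $L$-values.

## 1. Introduction

We prove the non-commutative Iwasawa main conjecture over CM fields, and deduce the $p$-adic Artin conjecture and the main conjecture for every Artin motive over such a field.

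Let $F$ be a CM field with maximal real subfield $F^+$, and let $p$ be an odd prime. Fix an isomorphism $\mathbb C\cong\mathbb C_p$ and a $p$-ordinary CM type $\Sigma$. Thus the set $P$ of primes induced by $\Sigma$ and its conjugate $\bar P$ partition the primes above $p$. The prime $p$ may ramify in $F$. Put $W=W(\overline{\mathbb F}_p)$. Let $F_{\max}$ be the compositum of the $\mathbb Z_p$-extensions of $F$, with Galois group $\Gamma_{\max}$.

A Hecke character $\eta$ has *type* $(\alpha,\beta)$ if $\eta((\lambda))=\prod_{\sigma\in\Sigma}\sigma(\lambda)^{-\alpha_\sigma}\overline{\sigma(\lambda)}^{\beta_\sigma}$ for $\lambda\equiv1$ modulo its conductor. Its *weight* is $\alpha_\sigma-\beta_\sigma$. We call $\eta$ *critical* if all $\alpha_\sigma\ge1$ and $\beta_\sigma\ge0$, and *central* if its weight is $1$. Let $S$ be a finite set of primes containing those above $p$, and put $S'=S\setminus P$. For an Artin representation $\rho$ of $G_F$ and a critical $\eta$, set
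$$
\mathcal L_S(\rho\otimes\eta)=\Big(\Omega(\eta)\prod_{\sigma\in\Sigma}i^{-\alpha_\sigma}\Gamma_{\mathbb C}(\alpha_\sigma)\Big)^{\dim\rho}
\frac{L^{S'}(\rho\otimes\eta,0)}{\prod_{v\in P}\epsilon_v(\rho\otimes\eta)\,L_v((\rho\otimes\eta)^\vee,1)} .
$$
Here the Euler factors at $S'$ are omitted, and $\epsilon_v$ refers to the standard additive character and the self-dual measure. The ratio of periods $\Omega(\eta)$ depends only on the type (Lemma 2.1 and Remark 2.3).

We recall what is known. For characters, these numbers were interpolated by Katz [Kat] and Hida–Tilouine [HT1]. Kings and Sprang [KS] treated finite extensions of $F$ in which $p$ is unramified. The abelian main conjecture is Rubin's theorem [Ru] when $F$ is imaginary quadratic. For general $F$ there are the anticyclotomic results of [HT2] and [Hi]. There is also one divisibility, due to Hsieh [Hs] and completed in [BHTY], which requires among other things that $p$ not divide the discriminant or the relative class number.

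Hara and Ochiai [HO] consider $F$ and $\rho$ unramified at $p$, with $\rho$ cutting out a CM field. They prove integrality and the main conjecture for $\rho$, assuming the abelian main conjecture for all intermediate fields. They point out that it seems hard to give a non-abelian example satisfying this assumption.

Let $F_\infty/F$ be a Galois extension unramified outside $S$ whose group $\mathcal G$ has an open pro-$p$ subgroup. Put $\mathbb T=\mathbb Z_p[[\mathcal G]](1)$, where $\sigma\in G_F$ acts on $\mathbb Z_p[[\mathcal G]]$ by right multiplication by $\sigma^{-1}$. The Selmer complex is
$$
C_{S,\mathcal G}=\operatorname{Cone}\Big(R\Gamma(G_{F,S},\mathbb T)\to\bigoplus_{v\in P}R\Gamma(F_v,\mathbb T)\Big)[-1].
$$

**Theorem A.** *There is a square matrix $\Theta$ over $W[[\mathcal G]]$ with the following properties.*

1. *The complex $W[[\mathcal G]]\otimes^{\mathbb L}C_{S,\mathcal G}$ is isomorphic to $W[[\mathcal G]]^m\xrightarrow{\Theta}W[[\mathcal G]]^m$, placed in degrees $1$ and $2$.*
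2. *For every Artin representation $\rho$ of $\mathcal G$ and every critical non-central $\eta$ factoring through $\mathcal G$,*
$$\det(\rho\otimes\eta)(\Theta)=\mathcal L_S(\rho\otimes\eta).$$

This is a main conjecture in the sense of [CFKSV] and [FK], stated so that no localisation of the Iwasawa algebra is needed. We assume nothing about $\mu$-invariants or Leopoldt's conjecture, and $\mathcal G$ may have $p$-torsion.

**Theorem B.** *Let $\rho$ be any Artin representation of $G_F$. Realise it on a lattice $T$ over a $p$-adic integer ring $\mathcal O$, and put $A=T\otimes\mathbb Q_p/\mathbb Z_p$ and $\widehat{\mathcal O}^{\rm ur}=\mathcal OW$. There is a unique $L_p(\rho)\in\widehat{\mathcal O}^{\rm ur}[[\Gamma_{\max}]]$ whose value at every critical non-central character $\eta$ of $\Gamma_{\max}$ is $\mathcal L_{P\cup\bar P}(\rho\otimes\eta)$. It generates the characteristic ideal of the dual Selmer group $\mathrm{Sel}_{A,\Sigma}(F_{\max})^\vee\widehat\otimes_{\mathcal O}\widehat{\mathcal O}^{\rm ur}$ of [HO, §4.1].*

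Thus Conjectures 3.4 and 4.4 of [HO] are true.

For central $\eta$, the function $L(\rho\otimes\eta,s)$ is not known to be finite at $s=0$. We obtain the interpolation formulae there whenever $\rho$ has a Brauer decomposition in which no term with negative coefficient has vanishing $L$-value. This includes all monomial $\rho$. We do not treat $p=2$.

**Strategy of the proof.** For every finite extension $L/F$ we construct an abelian $p$-adic $L$-function $g_L$. We prove a refined class number formula for it, and a congruence in cyclic $p$-extensions (§2).

We then compare $g_L$ with the determinant $f_L$ of the Selmer complex by differentiating in tamely ramified directions. The derivatives of $f_L$ are irreducible polynomials (§3), so unique factorisation separates the class number formula into its characters. This identifies $g_L$ with $f_L$ up to a substitution $\chi\mapsto\chi^a$, where $a\in\widehat{\mathbb Z}^\times$ does not depend on $L$. Congruences for CM Hilbert modular forms force $a=1$ (§4).

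Finally we glue the units $g_L/f_L$ into a unit of $W[[\mathcal G]]$ (§5). The appendix shows that cyclic congruences suffice for this over a number field.

**Remarks in comparison with preceding results.** Gluing by congruences is the method of Burns and Kato, carried out over totally real fields in [RW] and [Kak]. In the CM case, transfer congruences of degree $p$ were studied in [Bo] and [Ki], and an extension with an abelian subgroup of index two was treated in [BV]. Our fields $L$ are usually not CM, so $q$-expansions are unavailable. We use a fixed point argument instead.

Several tools are borrowed:

- The Eisenstein class is a variant of that of [KS].
- The class number formula is modelled on those of Gross [Gr] and Colmez [Co], and its proof uses the cocycles of Dasgupta–Spieß [DS].
- Auxiliary primes are chosen as by Mazur–Rubin [MR], in Sweeting's language of ultraprimes [Sw].
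- The divisibility in §4.2 is a tame version of the argument of [HT1, HT2].

**Notation.** Frobenius elements and class field theory are normalised geometrically. Hecke characters are identified with $p$-adic Galois characters, and $\kappa$ is the cyclotomic character.

The letter $L$ denotes a finite extension of $F$, of degree $2N$ over $\mathbb Q$. The symbols $\Sigma,P,\bar P$ also denote the induced sets for $L$, and $S'=S\setminus P$ as above. We write $\mathfrak G_{L,S}=G_{L,S}^{\rm ab}$, and $\chi_v$ for the restriction of $\chi$ to a decomposition group. The Frobenius $\varphi$ of $W$ acts on group rings through the coefficients. The transfer is $\mathrm{ver}$, and $\propto$ means equality up to a non-zero constant.

We fix a homomorphism $y\colon G_F\to\mathbb Z_p$, unramified outside $\bar P$, such that $y_v\neq0$ for all $v$ and $y_v$ is independent of $\log\kappa_v$ for $v\mid p$. To obtain it, apply a generic $\mathbb Q_p$-linear form to the logarithm of an unramified Hecke character of parallel type $(0,m)$ with $m>0$.

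## 2. The $p$-adic Hecke $L$-functions for extensions of a CM field

### 2.1. The Eisenstein class

Let $A_0/W$ be the canonical lift with complex points $\mathbb C^\Sigma/O_F$. For an $O_F$-lattice $\Lambda\subset L$ put $A_\Lambda=\Lambda\otimes_{O_F}A_0$. Let $Y\subset L_P$ be the trace dual of $\Lambda_P$. We identify the formal group of $A_\Lambda$ with $\operatorname{Spf}W[[Y]]$, functorially in $\Lambda$, so that the torsion points $L_P/\Lambda_P$ pair with $Y$ by the standard additive character. Its module of top forms is $\mathcal M=W[[Y]]\otimes\bigwedge^NY$. We fix a basis of $\bigwedge^NY$.

Let $\mathfrak c\ne1$ be a squarefree ideal prime to $S$ and to the number of roots of unity in $L$. Let $\psi_{\mathfrak c}$ be a character of $O_L/\mathfrak c$, non-trivial at each prime, viewed as a function on $L_{\mathfrak c}$ supported on $O_{\mathfrak c}$. Fix $\Lambda_P$ and $\Lambda_{\mathfrak c}=O_{\mathfrak c}$, and let $\Lambda$ shrink elsewhere. The transition isogenies are étale. The character $\psi_{\mathfrak c}$ defines a non-trivial line bundle $\mathscr L$ of order prime to $p$, so
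$$R\Gamma(A_\Lambda,\mathscr L\otimes\Omega^N)=0.\tag{2.1}$$

Let $\mathcal S$ be the module of $W$-valued Schwartz functions on the finite adèles away from $P\mathfrak c$. Let $\mathcal S^0$ consist of those vanishing at $0$. A function invariant under $\Lambda$ is a cycle supported on a set $D$ of étale torsion sections, along which $\mathscr L$ is canonically trivial. It has a class in the local cohomology along $D$, which is concentrated in degree $N$. By (2.1), this local cohomology is $R\Gamma(A_\Lambda\setminus D,\mathscr L\otimes\Omega^N)[-1]$.

Pass to the limit over $\Lambda$ and $D$, and restrict to the formal group. We obtain
$$\mathrm{Eis}\colon\mathcal S^0\longrightarrow\mathcal M[N-1].$$
This is a morphism in the equivariant derived category of any group of $F$-linear automorphisms of $L$ preserving $\Lambda_P$ and $\psi_{\mathfrak c}$. On all of $\mathcal S$ we can restrict to the complement of the zero section in $\operatorname{Spec}W[[Y]]$. Comparing localisation triangles shows that the composite
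$$W=\mathcal S/\mathcal S^0\to\mathcal S^0[1]\to\mathcal M[N]\tag{2.2}$$
is, up to sign, the equivariant cycle class of the origin.

**Lemma 2.1.** *There is a homomorphism $\Omega$ from types to $\mathbb C_p^\times$ with the following property. Let $(\alpha,\beta)$ be a critical type of $F$, let $\Phi\in\mathcal S^0$, and let $h$ be a locally constant function on $Y$. Let $\Gamma\subset O_L^\times$ be a torsion-free subgroup of finite index which preserves these data and on which $\bar\gamma^\beta=\gamma^\alpha$. Evaluate $\mathrm{Eis}$ on $\Phi(u)u_{\bar P}^{\beta}$, integrate $h(x)x^{\alpha-1}$, and pair with the fundamental class of $\Gamma$. The result is*
$$
c_Y\Big(\Omega(\alpha,\beta)\prod_{\sigma\in\Sigma_F}i^{-\alpha_\sigma}\Gamma_{\mathbb C}(\alpha_\sigma)\Big)^{[L:F]}
\sum_{\lambda\in L^\times/\Gamma}\Phi(\lambda)\psi_{\mathfrak c}(\lambda)\hat h(\lambda)\frac{\bar\lambda^\beta}{\lambda^\alpha|\mathrm N\lambda|^s}\Big|_{s=0}.
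$$
*Here $\hat h$ is the self-dual Fourier transform, and $c_Y\in W^\times$ depends only on $L$ and the basis of $\bigwedge^NY$.*

*Proof.* ▶ *Passage to $\mathbb C$.* The polynomials of degree at most $j$ on $\Lambda_{\bar P}$ form a $p$-adic local system on $A_\Lambda$. By Grothendieck's existence theorem they define a unipotent bundle $\mathscr P_j=\operatorname{Sym}^j\mathscr P_1$. The vanishing (2.1) persists after tensoring with $\mathscr P_j$. The corresponding class computes $\mathrm{Eis}$ on polynomials, as one sees modulo each $p^n$.

Since $A_\Lambda$ is ordinary, $\mathscr P_1$ is the universal extension of a trivial bundle by $\mathscr O$. Over $\mathbb C$ the affine functions of $\bar\lambda$ define the same extension. The comparison is functorial in $\Lambda$, so it rescales the $\sigma$-coordinate by a constant depending only on $\sigma|_F$. The same holds for the $p$-adic and complex coordinates $z_\sigma$ on the Lie algebra. These constants, with signs and powers of $2\pi i$, define $\Omega$.

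The two horizontal splittings of $\mathscr P_1$ near a torsion point agree. Indeed, a coordinate of their difference is a power series with $q(az)=\overline{\sigma(a)}q(z)$ for all $a\in O_F$ congruent to $1$ modulo the order of the point. Such a series is zero.

▶ *The complex computation.* For $t\in\mathbb R_{>0}^N$, the form
$$\phi(z,t)=e^{-\sum t_\sigma|z_\sigma|^2}\bigwedge_\sigma d(t_\sigma\bar z_\sigma)\wedge dz$$
is closed for $\bar\partial+d_t$. Consider $\sum_\lambda\Phi(\lambda)\psi_{\mathfrak c}(\lambda)\bar\lambda^\beta\phi(z-\lambda,t)$, summed over $\lambda$ with $\lambda_P\in\Lambda_P$. When $t$ is scaled to infinity, it tends to the current of our cycle. When $t$ is scaled to zero, it decays rapidly by Poisson summation, since $\psi_{\mathfrak c}$ has mean zero. Its integral over the scaling therefore represents our class, with $\mathbb R_{>0}^N/\mathbb R_{>0}$ as the universal cover of $B\Gamma$.

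After shrinking $\Gamma$, we may assume that $h$ is the character attached to a torsion point $z_0$. Apply $\partial_z^{\alpha-1}$ at $z_0$, use the splitting above, and integrate over $t$ modulo $\Gamma$. Writing $\lambda$ for $\lambda-z_0$, each term contributes, up to sign,
$$\bar\lambda^{\alpha+\beta}\int e^{-\sum t_\sigma|\lambda_\sigma|^2}t^{\alpha}\frac{dt}t=\bar\lambda^\beta\lambda^{-\alpha}\prod_\sigma\Gamma(\alpha_\sigma).$$
Inserting $\prod t_\sigma^s$ justifies the unfolding and gives the analytic continuation.

Finally let $\delta=\det(\sigma e_i)$ for the basis $(e_i)$ of $\Lambda_P$. The change from $dz$ to the basis of $\bigwedge^NY$ contributes $\delta$. The change to the self-dual measure contributes $p^{-\operatorname{ord}_p\delta}$. Their product is a square root of an element of $\mathbb Z_p^\times$, so it lies in $W^\times$. ∎

### 2.2. Construction of the $p$-adic $L$-functions

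Let $U=\prod U_v\subset\widehat O_L^\times$ be an open subgroup which is maximal outside $S\mathfrak c$ and has $U_{\mathfrak c}=1+\mathfrak c$. Let $Y$ be stable under $U_P$ and contain it. Put $\Phi=1_{\widehat O^{S\mathfrak c}\times U_{S'}}$ and $\Gamma=L^\times\cap U$.

Translate $\Lambda_P$, $\psi_{\mathfrak c}$ and $\Phi$ by a finite idèle $t$. Then $\mathrm{Eis}$ gives a class of $\Gamma$ with values in measures in the variables $(x,u)\in U_P\times U_{S'}$. For a continuous function $h$ on $\mathfrak G_{L,S}$, integrate $h(t^{-1}xu^{-1})\mathrm N(x)^{-1}$ and pair with $[\Gamma]$. Summing over $t\in L^\times\backslash\mathbb A_{L,f}^\times/U$ defines a measure $g^{\rm geom}$ on $\mathfrak G_{L,S}$.

**Theorem 2.2.** *There is a unique $g_{L,S}\in W[[\mathfrak G_{L,S}]]$ whose value at every character $\chi\cdot\eta|_{G_L}$ of $\mathfrak G_{L,S}$, with $\chi$ of finite order and $\eta$ critical, is $\mathcal L_S(\operatorname{Ind}_L^F\chi\otimes\eta)$. Here the omitted Euler factors are those of $L$ at $S'$. Up to a unit of $W$, which up to sign is independent of $S$ and $U$, the measure $g^{\rm geom}$ equals*
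$$g_{L,S,\mathfrak c}:=g_{L,S}\prod_{\mathfrak q\mid\mathfrak c}(1-\mathrm N\mathfrak q\,\mathrm{Fr}_{\mathfrak q}).$$

*Proof.* Write $\xi=\chi\eta$. By Lemma 2.1, $g^{\rm geom}(\xi)$ is the constant in that lemma times $\operatorname{vol}(U)^{-1}$ times Tate's zeta integral of
$$1_{\widehat O^{S\mathfrak c}}\otimes\xi^{-1}1_{U_{S'}}\otimes\psi_{\mathfrak c}\otimes\widehat{\xi1_{U_P}}.$$
The normalised local integrals at $S'$ equal $1$. At $\mathfrak q\mid\mathfrak c$ we get $-(1-\mathrm N\mathfrak q\,\xi(\mathfrak q))L_{\mathfrak q}(\xi,0)$. At $P$ the local functional equation gives the stated factor. Induction changes the self-dual $\epsilon$-factors by a fourth root of unity independent of $\xi$. Hence $g_{L,S,\mathfrak c}$ exists.

As the prime $\mathfrak c$ varies, the elements $1-\mathrm N\mathfrak c\,\mathrm{Fr}_{\mathfrak c}$ generate an ideal of height at least two in the Cohen–Macaulay ring $W[[\mathfrak G_{L,S}]]$. So $g_{L,S}$ is integral. Uniqueness holds because a measure is determined by the finite order twists of one character. ∎

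Values of large weight are non-zero. So $g_{L,S}$ is a non-zero-divisor, and remains one after push-forward to a subfield containing $F$. Adding a prime $v$ to $S$ multiplies it by $1-\mathrm{Fr}_v$. Its values respect linear relations among induced characters, first for twists by $\eta$ of large weight and then by density.

**Remark 2.3.** Suppose two non-zero measures differ at critical characters by a factor depending only on the type. Comparing finite order twists shows that this factor is constant. Hence, when $p$ is unramified in $F$, $\Omega(\eta)$ is the ratio of CM periods in [HO], and our interpolation formula is theirs, with the Euler factors at $\bar P$ always removed.

### 2.3. A class number formula

Let $\mathfrak c$ be prime and put $s=|S'|$. Let $\Gamma_S\cong\mathbb Z^{N+s-1}$ be the group of $S'$-units congruent to $1$ modulo $\mathfrak c$. Let $h_S$ be the order of the quotient of the ray class group of conductor $\mathfrak c$ by the primes in $S'$. Consider the map $\iota$ from $\Gamma_S\otimes\mathbb Z_p$ to the pro-$p$ part of $O_P^\times$.

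Let $G$ be a finite $p$-quotient of $\mathfrak G_{L,S}$ unramified at $P$, and let $I\subset W[G]$ be the augmentation ideal. If $\operatorname{coker}\iota$ is finite, put
$$\mathrm{Reg}=h_S\,|\operatorname{coker}\iota|\,\det(\mathrm{rec}_v(\varepsilon_i)-1)\in I^{s-1}/I^s.$$
Here $(\varepsilon_i)$ is a basis of $\ker\iota$, and $v$ runs over $S'$ with one prime omitted. Otherwise put $\mathrm{Reg}=0$.

**Proposition 2.4.** *Modulo $I^s$, the image of $g_{L,S,\mathfrak c}$ is a unit of $W$ times $\mathrm{Reg}$.*

*Proof.* Take $Y=O_P$ and $U_S$ maximal. Let $m\colon\mathcal M\to W$ be integration of $\mathrm N(x)^{-1}$ over $O_P^\times$. Let $\chi$ be the tautological character with values in $W[G]/I^s$.

▶ *Reduction to the origin.* For $v\in S'$, let $\gamma\in\Gamma_S$ act on functions on $L_v$ by $\chi_v(\gamma)^{-1}$ times translation. Then $z_v(\gamma)=\chi_v^{-1}(1_{\gamma O_v}-1_{O_v})$ is a cocycle. The cup product $z=z_1\cdots z_s$ is pulled back from the generator of $H^s(\mathbb Z^s,\mathbb Z[\mathbb Z^s])$. So $z\cap[\Gamma_S]$ is the sum, over cosets of the image of $\Gamma_S$ in $\mathbb Z^s$, of the cycles used in §2.2 (compare [DS, §3]). Therefore
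$$g^{\rm geom}(\chi)=\pm\sum_t\chi(t)^{-1}\langle m\circ\mathrm{Eis}_t(z),[\Gamma_S]\rangle,$$
a sum of $h_S$ terms.

In the module of all Schwartz functions write $z_v=d1_{O_v}+b_v$. Then $b_v\equiv0$ modulo $I$, and $b_v(\gamma)(0)=1-\chi_v(\gamma)^{-1}$. Since $b_1\cdots b_s=0$, we have
$$z=d\sum_j\pm\,b_1\cdots b_{j-1}1_{O_j}z_{j+1}\cdots z_s .$$
Only the term $j=s$ is non-zero at the origin. So $z$ is the boundary of $\pm\bigcup_{v<s}(\mathrm{rec}_v-1)$ for the sequence $\mathcal S^0\to\mathcal S\to W$. By (2.2),
$$g^{\rm geom}(\chi)=\pm h_S\Big\langle e\cup\bigcup_{v<s}(\mathrm{rec}_v-1),[\Gamma_S]\Big\rangle,\tag{2.3}$$
where $e$ is the image under $m$ of the class of the origin.

▶ *The local class.* The class of the origin generates $\operatorname{Ext}^N_{W[[Y]]}(W,\mathcal M)=H^N(Y,\mathcal M)$, and the lower groups vanish. So it comes from a unique continuous class $\theta\in H^N(Y\rtimes O_P^\times,\mathcal M)$.

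Put $U_n=1+p^nO_P$. For large $n$, continuity shows that the augmentation of $\theta$ modulo $p$ on $Y\rtimes U_n$ is the cup product of the coordinates of $Y/p$. Now apply Shapiro's lemma and the isomorphism $Y\cong p^nY$. The coefficient of $\theta|_{U_n}$ at a coset $x+p^nY$ is then, modulo $p$ and up to sign, the cup product of the coordinates of $\gamma\mapsto(\gamma-1)x/p^n$. For a unit $x$ this generates $H^N(U_n,\mathbb F_p)$.

All unit cosets contribute equally to $e|_{U_n}$, because $m$ is invariant. So $e|_{U_n}$ is $[O_P^\times:U_n]$ times a generator of $H^N(U_n,\mathbb Z_p)$. Modulo torsion and units, $e$ is therefore $|\mu(L_P)|$ times the determinant form on $O_P^\times/\mu(L_P)$. Substituting in (2.3) gives the claim. ∎

### 2.4. Congruences in cyclic extensions

Let $L'/L$ be cyclic with group $Q$ of order $p^k>1$, unramified outside $S$. Let $C\subset Q$ have order $p$, and put $L''=L'^C$. Take $\mathfrak c$ to be a prime of $L$, and use the primes above $S$ and $\mathfrak c$ in $L'$ and $L''$.

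**Proposition 2.5.** *There is $c\in W^\times$, independent of $S$, such that for every finite $Q$-stable quotient $B$ of $\mathfrak G_{L',S}$,*
$$g_{L',S,\mathfrak c}\equiv\pm c\,\varphi\,\mathrm{ver}(g_{L'',S,\mathfrak c})\pmod{\operatorname{tr}_QW[B]}.$$

*Proof.* An invariant element of $W[B]$ is a trace exactly when each coefficient is divisible by the order of the corresponding stabiliser. We shall show, for $Q$-invariant $h\colon B\to\mathbb Z$, that
$$g_{L'}^{\rm geom}(h)\equiv\pm\varphi\,g_{L''}^{\rm geom}(h\circ\mathrm{ver})\pmod{|Q|}.$$
The proof applies with the same choices and sign to every non-trivial subgroup of $Q$, so this suffices. We work over $W/p^k$.

▶ *Choice of level.* Pull back $\psi_{\mathfrak c}$ from $L$ by the trace. Take $Y'\ni1$ free over $O_{L,P}[Q]$. At $v\in S$ take $U'_v=1+\mathfrak L_v$, where $\mathfrak L_v$ is a sufficiently small multiple of a free $O_{L,v}[Q]$-lattice. Then $U'$ is cohomologically trivial, $h$ is constant on its cosets, and $\mathrm N(x)=1$ on $U'_P$. In particular we may trivialise $\Omega^{N'}$ equivariantly. For $L''$ use $U''=U'^C$ and $Y''=\operatorname{Tr}Y'=Y'^C$.

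The group $Q$ acts on the closed oriented manifold
$$M'=L'^\times\backslash\big(\mathbb A_{L',f}^\times/U'\times\mathbb R_{>0}^{N'}/\mathbb R_{>0}\big).$$
By Hilbert's Theorem 90 and $H^1(C,U')=0$, the fixed locus of $C$ is the analogous manifold $M''$. Outside it, $Q$ acts freely. The Euler class $e_\nu$ of its normal bundle comes from the $Q$-representation $\mathbb R^J/\mathbb R^{J/C}$, where $J$ is a free $Q$-set with $N'$ elements.

The stabiliser in $L'^\times\rtimes Q$ of a coset $tU'$ acts $F$-linearly on $L'$. So the construction of §2.2 gives a class $c'\in H_Q^{N'-1}(M')$ with integral $g_{L'}^{\rm geom}(h)$. Similarly we have $c''\in H^{N''-1}_Q(M'')$. We claim that
$$c'|_{M''}=\pm e_\nu\cup\varphi(c'').\tag{2.4}$$
Granting this, $c'$ differs from the Gysin image of $\pm\varphi(c'')$ by a class supported on the free locus. The integral of such a class is divisible by $|Q|$, which proves the proposition.

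▶ *A local identity.* On a component of $M''$, let $i\colon A''\to A'$ be the natural map of abelian schemes. Let $\mathrm{Fr}$ be the $\varphi$-semilinear lift of absolute Frobenius on $A''$. Let $\delta',\delta''$ be the equivariant local cohomology classes of the origins. We show that
$$i^*\delta'=\pm e_\nu\cup\mathrm{Fr}^*\delta''.\tag{2.5}$$
Both sides come from continuous classes of $U''_P\rtimes Q$ with discrete coefficients, since local cohomology is the direct limit of the continuous cohomology of the groups $p^nY$. We may shrink $U'_P$ without changing $Y'$. So it suffices to prove (2.5) for the group $Q$.

Identify $J$ with a basis of $Y'$, and put $T_j=[j]-1$. Pull back the Čech complex $\bigotimes_J(\mathscr O\to\mathscr O[1/T_j])$. For each $\bar j\in J/C$, the $p$ factors above $\bar j$ give the complex $\mathscr O\to\mathscr O[1/T_{\bar j}]\otimes C^\bullet$. Here $C^\bullet$ is the cochain complex of the simplex on that fibre. The top cochain of the product of these simplices is a Thom class, whose image in the cohomology of $Q$ is $e_\nu$. Hence $i^*\delta'=\pm e_\nu\cup[\prod T_{\bar j}^{-p}]$.

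On the other hand, $\mathrm{Fr}^*\delta''=[\prod((1+T_{\bar j})^p-1)^{-1}]$, and each factor is congruent to $T_{\bar j}^{-p}$ modulo $p$. Expand the product. An error term with stabiliser $Q_1\supset C$ is divisible by $p^{|Q_1/C|}$, hence by $|Q_1|$. The sum over its orbit is therefore killed by $e_\nu$. This proves (2.5).

▶ *Proof of (2.4).* With our choice of level, the cycle is a single torsion section, which lies in $A''$. It is preserved by $\mathrm{Fr}$. Also $i^*\mathscr L'=\mathscr L''^{\,p}=\mathrm{Fr}^*\mathscr L''$ has no cohomology. An Eisenstein class is thus determined by its residue. Translating (2.5) to the section gives
$$i^*\mathrm{Eis}'=\pm e_\nu\cup\mathrm{Fr}^*\mathrm{Eis}''.$$

On measures, $i^*$ is push-forward by the trace, and $\mathrm{Fr}^*$ is $\varphi$ composed with push-forward by $p$. Integrate $1_{pU''_P}$. We obtain (2.4), except that $1_{U'_P}$ is replaced by $1_{pU''_P}\circ\operatorname{Tr}$.

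These two functions agree on $Y'^C$. Since $U''_P$ is torsion-free, $Q$ acts freely on $(Y'\setminus Y'^C)/U''_P$. So their difference is the $Q$-trace of a $U''_P$-invariant function. Its contribution is a corestriction from $H^{N'-1}(M'')$, which is zero because $\dim M''<N'-1$. ∎

## 3. Selmer complexes and their tame derivatives

### 3.1. Determinants

The complex $C_{S,\mathcal G}$ is perfect and commutes with change of coefficients [FK, §1.6]. With simple coefficients, its $H^0$ vanishes because $P\ne\emptyset$, and its $H^3$ vanishes because $S'\ne\emptyset$. Its Euler characteristic is zero by Tate's formulae. So it is represented by a square matrix $\Phi_{S,\mathcal G}$ in degrees $1$ and $2$.

The function $V\mapsto\det V(\Phi_{S,\mathcal G})$ is unique up to the determinant function of a unit. Adding $v$ to $S$ multiplies it by $\det V(1-\mathrm{Fr}_v)$, up to the same ambiguity. Units lift along surjections of profinite rings. Adjusting the matrices along a cofinal sequence of pairs $(S,\mathcal G)$, and then for the other pairs, we make all these relations exact.

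Restricting scalars to open subgroups and abelianising gives elements $f_{L,S}\in\mathbb Z_p[[\mathfrak G_{L,S}]]$. If $S$ does not come from $F$, enlarge it and divide by the extra Euler factors. Each $f_{L,S}$ is a determinant of the Selmer complex over $L$. These elements satisfy the same Euler and induction relations as the $g_{L,S}$.

**Proposition 3.1.** *In the situation of §2.3, $(1-\mathrm N\mathfrak c\,\mathrm{Fr}_{\mathfrak c})f_{L,S}$ is also a unit times $\mathrm{Reg}$ modulo $I^s$.*

*Proof.* This element is a determinant of the complex with the strict condition at $P\cup\{\mathfrak c\}$. At the trivial character, Kummer theory gives $H^1=\ker\iota$. Class field theory shows that $H^2$ is an extension of $\ker(\mathbb Z_p^{S'}\to\mathbb Z_p)$ by a group whose order is the $p$-part of $h_S|\operatorname{coker}\iota|$.

Put the matrix modulo $I$ in Smith normal form. If that group is infinite, the corank is at least $s$ and the determinant lies in $I^s$. Otherwise the determinant is, modulo $I^s$ and up to a unit, $|H^2_{\rm tors}|$ times the determinant of the Bockstein map. That map is $\varepsilon\mapsto\pm(\mathrm{rec}_v(\varepsilon)-1)_v$. ∎

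### 3.2. Algebraic preliminaries

Fix a non-principal ultrafilter on $\mathbb N$, and take limits along it. By an *ultraprime* we mean a sequence $w=(w_n)$ of primes of $L$ whose norms tend to $1$ $p$-adically. We write $\mathrm{Fr}_w,\tau_w\in G_L^{\mathbb N}$ for sequences of Frobenius elements and of tame generators, the latter normalised by a basis of $\mathbb Z_p(1)$.

Let $O$ be a compact discrete valuation ring of residue characteristic $p$, with fraction field $E$. For a finite set $T$ of ultraprimes, the cohomology of $G_{L,S\cup T_n}$ with fixed finite coefficients has bounded order. Take its limit over $n$, then the inverse limit over the coefficients, and tensor with $E$. This is *patched cohomology* [Sw, §2]. The Poitou–Tate sequences pass to the limit.

A patched class is represented by a sequence of cocycles of increasing precision, hence by a cocycle on $G_L^{\mathbb N}$. The local group $H^1(L_w,E(\theta))$ is zero if $\theta(\mathrm{Fr}_w)\neq1$. Otherwise it has dimension two, and the local pairing is
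$$\langle b,b^*\rangle_w=\pm\big(b(\mathrm{Fr}_w)b^*(\tau_w)-b(\tau_w)b^*(\mathrm{Fr}_w)\big).$$
By Chebotarev's theorem, any $\sigma\in G_L^{\mathbb N}$ with $\kappa(\sigma)=1$ can be realised as $\mathrm{Fr}_w$ for a new ultraprime $w$ of degree one, as far as its limit in $G_L$ and finitely many given cocycles are concerned.

A *datum* is a pair $(T,\mathcal X)$, where $\mathcal X$ is a finitely generated $\mathbb Z_p$-module of patched homomorphisms $G_L\to\mathbb Z_p$ unramified outside $\bar P\cup T$. Let $(x_i)$ be a basis of $\mathcal X$, and let $\psi\colon\mathfrak G_{L,S}\to O^\times$ be a character. Evaluate $f_{L,S\cup T_n}$ and $g_{L,S\cup T_n}$ at $\psi\prod(1+X_i)^{x_{i,n}}$ and pass to the limit. We get power series $f_S(\psi,X)$ and $g_S(\psi,X)$. For $g$, the limit replaces $W$ by the Witt ring of an ultrapower of $\overline{\mathbb F}_p$. This faithfully flat extension is harmless, and we suppress it.

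Homogeneous parts of these series are polynomial functions of $x\in\mathcal X$. Where $x$ is unramified at $w$, both series split off an Euler factor. Its initial form is
$$1-\psi(\mathrm{Fr}_w)\ \text{ if this is non-zero},\qquad -x(\mathrm{Fr}_w)\ \text{ otherwise}.\tag{3.1}$$

Assume $\psi_v\neq\kappa$ for $v\in P$. Put $Z_\psi=\{v\in S'\cup T:\psi_v=1\}$. Let $r=|Z_\psi|$ if $\psi\ne1$, and $r=|Z_\psi|-1$ if $\psi=1$. Let $H$ be the space of classes in $H^1(E(\kappa\psi^{-1}))$ that are unramified outside $S\cup T$ and trivial at $P$. Write $\mathsf f_\psi$ and $\mathsf g_\psi$ for the terms of degree $r$ in the two series.

**Lemma 3.2.** *We have $\dim H\ge r$, and $f_S(\psi,X)$ has order at least $\dim H$. If $H$ has a basis $b_1,\dots,b_r$, then $\mathsf f_\psi(x)\propto\det\langle b_i,x\rangle_v$. Here $v$ runs over $Z_\psi$, with one prime omitted if $\psi=1$.*

*Proof.* The complex at $X=0$ has $H^1=H$. Its $H^2$ has the same dimension and maps onto $E^{Z_\psi}$, or onto the vectors with sum zero if $\psi=1$. The Bockstein map is cup product with $x$. Now argue as in Proposition 3.1. ∎

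For non-zero $l_v\in H^1(L_v,E)$, $v\in Z_\psi$, let $H(l)\subset H$ be the subspace orthogonal to all $l_v$.

**Lemma 3.3.** *Let $M/L$ be an abelian extension containing $\mu_{p^\infty}$. Let $\mathcal N\subset G_L^{\mathbb N}$ consist of the sequences whose limit fixes $M$.*

(a) *For a character $\theta\neq1$ of $\operatorname{Gal}(M/L)$, restriction embeds $H^1(E(\theta))$ in $\operatorname{Hom}(\mathcal N,E)$. The images for distinct $\theta$ are independent. In characteristic zero, independent homomorphisms have Zariski dense joint image.*

(b) *Suppose a Selmer group $H_0$ of dimension $d$ embeds in $\operatorname{Hom}(\mathcal N,E)$, and its dual $H_0^*$ has image of dimension at least $d$. Then there is a set $T$ of $d$ ultraprimes, with Frobenius elements in $\mathcal N$, such that evaluation $H_0\to E^T$ is bijective and relaxing the conditions at $T$ does not enlarge $H_0$.*

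(c) *Given $T_1$ and $\sigma_0$ with $\kappa(\sigma_0)=1$, there is a set $T_0$ with Frobenius elements in $\sigma_0\mathcal N$ such that the homomorphisms unramified outside $T_1\cup T_0$ span $\bigoplus_{w\in T_1}H^1(L_w,\mathbb Q_p)$.*

(d) *Suppose $Z_\psi\subset T$ and $H(l)=0$. Complete each $l_v$ to a basis $l_v,m_v$. For $x_v=z_vl_v+m_v$ we have $\mathsf f_\psi\propto\det(\operatorname{diag}(z_v)+R)$, with a constant matrix $R$. There are independent classes $b_v\in H^1(E(\kappa\psi^{-1}))$ and independent classes $b_v^*\in H^1(E(\psi))$ with the following property. If we add an ultraprime $w$ with $\psi(\mathrm{Fr}_w)=1$, taking $l_w,m_w$ dual to $\mathrm{Fr}_w,\tau_w$, then $R$ is bordered by*
$$R_{wv}=\pm b_v(\mathrm{Fr}_w),\qquad R_{vw}=\pm b_v^*(\mathrm{Fr}_w).$$

*Proof.* (a) The kernel is $H^1(\operatorname{Gal}(M/L),E(\theta))=0$, and the images lie in distinct eigenspaces. In characteristic zero the Zariski closure of a subgroup of $E^n$ is a subspace.

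(b) A group is not the union of two proper subgroups. So we can choose primes one at a time, each lowering the kernels of evaluation on both $H_0$ and $H_0^*$. In the end $H_0^*\to E^T$ is onto, and reciprocity gives the last assertion.

(c) By (a), choose $T_0$ such that no non-zero class in $H^1(\mathbb Q_p(1))$ unramified outside $p$ and $T_1$ vanishes at $T_0$. Then apply Poitou–Tate duality.

(d) Define $b_v\in H$ by $\langle b_v,l_{v'}\rangle_{v'}=\delta_{vv'}$. By Lemma 3.2 we may take $R_{v'v}=\langle b_v,m_{v'}\rangle_{v'}$. By duality there is a class $b^*_v$ which is congruent to $m_v$ modulo $l_v$ at $v$ and satisfies the conditions dual to $H(l)$ elsewhere. The first formula is immediate. The second is the reciprocity law for $b_w$ and $b_v^*$. ∎

**Lemma 3.4.** *Let $E$ have any characteristic. Suppose that $\psi_v\ne1$ for $v\in S'$ and $\psi_v\ne\kappa$ for $v\in P$. Then there is a datum with $\mathsf f_\psi\neq0$ in which every $\mathrm{Fr}_w$ has trivial limit in $G_L^{\rm ab}$.*

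*Proof.* Let $M$ be obtained from $L^{\rm ab}$ by adjoining all $p$-power roots of elements of $L^\times$. The group $G_L^{\rm ab}$ acts on $\operatorname{Gal}(M/L^{\rm ab})$ by $\kappa$, and $\psi\ne1,\kappa$. So the injectivity in Lemma 3.3(a) holds for this $M$ and $\theta=\psi,\kappa\psi^{-1}$. The proof of (b) therefore applies to the Selmer group with no auxiliary primes, and gives a set $T$.

Each $w\in T$ splits in the limit in $M$. By class field theory there is a patched homomorphism $x_w$, ramified only at $w$, with $x_w(\tau_w)=1$. Lemma 3.2 gives $\mathsf f_\psi(\sum x_w)\propto\det(b_i(\mathrm{Fr}_w))\neq0$. ∎

### 3.3. Generic data

Call a finite order character $\chi$ of $G_L$ *good* if its $p$-primary part is non-trivial on $G_{L(\mu_{p^\infty})}$ and on each decomposition group at $\bar P$. Good characters are dense in the following sense: a measure on $\mathfrak G_{L,S}$ vanishing at all of them is zero. Indeed, it is killed by a finite product of elements $\gamma-1$ with $\gamma$ of infinite order.

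For good $\chi$ we take $S$ minimal unless stated otherwise. Then $Z_\chi\subset T$.

Let $\Xi$ be a finite set of good characters, stable under $\chi\mapsto\chi^j$ for $j\in\widehat{\mathbb Z}^\times$. Suppose some $\sigma_0$ has $\kappa(\sigma_0)=1$, $y(\sigma_0)\ne0$, and $\chi(\sigma_0)\ne1$ for all $\chi\in\Xi$. This holds when $\Xi$ is a single orbit.

**Proposition 3.5.** *Every datum is contained in a datum $(T_1\sqcup T_0,\mathcal X)$, with the original primes in $T_1$, which is* generic *for $\Xi$ in the following sense.*

1. *The module $\mathcal X$ contains $y$ and spans $\bigoplus_{T_1}H^1(L_w,\mathbb Q_p)$. For $w\in T_0$ we have $y(\mathrm{Fr}_w)\ne0$ and $\chi(\mathrm{Fr}_w)\ne1$ for all $\chi\in\Xi$.*
2. *For every power $\psi$ of every $\chi\in\Xi$, the form $\mathsf f_\psi$, taken with the set $S$ of $\chi$, is non-zero.*
3. *The forms $\mathsf f_\chi$, $\chi\in\Xi$, are absolutely irreducible and pairwise non-proportional.*

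*Proof.* Let $M$ be cut out by $\Xi$, $\kappa$ and $y$. For each $\psi$ in (2), consider $H(l)$ with no auxiliary primes and with $l_v=y_v$. If $\psi\ne1$, its dual has the same dimension, and Lemma 3.3(b) applies.

If $\psi=1$, the dual has dimension one greater. The homomorphisms vanishing on $\mathcal N$ are spanned by $y$ and $\log\kappa$, and of these only the multiples of $y$ satisfy the conditions at $\bar P$. So (b) applies again. Add the resulting sets $T_\psi$ to the given primes, together with one more prime $v_1$ with Frobenius in $\mathcal N$.

For each $\chi\in\Xi$ we have $H(l)=0$ if $l$ is ramified exactly at $T_\chi$. Hence a Zariski generic $l$ has $H(l)=0$ for all $\chi\in\Xi$ at once. By (a) and (d), we can add a last prime $w$, with Frobenius in $\mathcal N$, such that all products $R_{wv}R_{vw}$ are non-zero and $R_{wv_1}R_{v_1w}$ takes distinct values for distinct $\chi$. This completes $T_1$. Choose $T_0$ by (c), so that (1) holds.

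The polynomial $\det(\operatorname{diag}(z_v)+R)$ determines the products $R_{wv}R_{vw}$ through its principal minors. It has degree one in each variable, so a factorisation would partition the variables. It would then force $R_{wv}R_{vw}=0$ for some $v$. This proves (3).

For (2), evaluate at $y+\varepsilon x$, where $x$ is ramified at $T_\psi$ and is unramified and non-zero at the rest of $T_1$. As $\varepsilon\to0$, the local lines tend to a system $l$ with $H(l)=0$. For $\psi=1$ we may omit a prime of $\bar P$, by reciprocity for $y$. Lemma 3.2 now gives (2). ∎

## 4. The main conjecture for abelian characters

### 4.1. Comparison up to a power map

**Proposition 4.1.** *For each good $\chi$ there is a unique $j=j(\chi)\in(\mathbb Z/\operatorname{ord}\chi)^\times$ such that, for every datum, $g(\chi,X)$ has order at least $|Z_\chi|$ and $\mathsf g_\chi\propto\mathsf f_{\chi^j}$. If $Z_\chi=T$, then*
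$$g(\chi)\,\mathsf f_{\chi^j}=f(\chi^j)\,\mathsf g_\chi,\tag{4.1}$$
*where $g(\chi)$ and $f(\chi^j)$ are the values without auxiliary primes.*

*Proof.* First take a datum generic for the orbit of $\chi$. Apply Propositions 2.4 and 3.1 to each subfield of the cyclic extension cut out by $\chi$, and pass to the limit. The factor at $\mathfrak c$ has non-zero constant term and cancels.

The series $f$ for such a subfield is a product of series $f_S(\psi,X)$. By Proposition 3.5(2), its order is exactly one less than the number of primes above $S'\cup T$. So $f$ and $g$ for that subfield have the same initial form, up to a unit. Möbius inversion gives
$$\prod_{j}\operatorname{in}g(\chi^j,X)=(\text{unit})\prod_j\mathsf f_{\chi^j},\qquad j\in(\mathbb Z/\operatorname{ord}\chi)^\times,\tag{4.2}$$
where $\operatorname{in}$ denotes the initial form.

By (3.1), $g(\chi^j,X)$ vanishes wherever the local component $x_w$ vanishes, for each $w\in Z_\chi$. These components are independent variables, so the order is at least $|Z_\chi|$. By (4.2) it is exactly $|Z_\chi|$. Unique factorisation and Proposition 3.5(3) give $\mathsf g_\chi=c\,\mathsf f_{\chi^j}$ for a unique $j$ and some $c\neq0$.

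Now consider a smaller datum with primes in $T_1$. Restrict to those $x$ which are unramified at the other primes of $T_1$, and cancel their factors (3.1), which are non-zero there. Then restrict to the smaller $\mathcal X$, on which $T_0$ contributes non-zero constants. This gives the assertion for the smaller datum with the same $j$. Any two data lie in a common generic one, so $j$ is independent of the datum. Comparing a datum having $Z_\chi=T$ with the empty datum gives (4.1). ∎

**Proposition 4.2.** *There is $a\in\widehat{\mathbb Z}^\times$ such that $j(\chi)\equiv a$ for all $L$ and all good $\chi$.*

*Proof.* ▶ *Cyclic restriction.* Let $L'/L$ be cyclic and suppose $\chi|_{L'}$ is good. Let $\omega$ run over the characters of $\operatorname{Gal}(L'/L)$. Take a datum generic for the orbits of all the $\chi\omega$. The induction relations hold also for minimal sets $S$, since the Euler factors to be cancelled are non-zero along $y$. With $j'=j(\chi|_{L'})$, they give
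$$\prod_\omega\mathsf f_{(\chi\omega)^{j(\chi\omega)}}\propto\prod_\omega\mathsf f_{\chi^{j'}\omega}.$$
By unique factorisation, $j(\chi)\equiv j'$ modulo the order of $\chi|_{L'}$.

▶ *A fixed field.* Let $\chi,\chi'$ be good. For $v\in\bar P$ choose $\mathbb Z_p$-independent elements $h_v,h_v'$ in the pro-$p$ part of $G_v^{\rm ab}$ with $\chi(h_v)\ne1$ and $\chi'(h'_v)\neq1$. By the Grunwald–Wang theorem there is $\chi_0$ with $\chi_0(h_v)=\chi(h_v)$ and $\chi_0(h'_v)=\chi'(h'_v)$. We may require its order to be divisible by both orders, and require it to be totally ramified at a new prime.

On the kernel of $\chi/\chi_0$, the characters $\chi$ and $\chi_0$ agree, are good, and have the order of $\chi$. So $j(\chi)\equiv j(\chi_0)$, and likewise $j(\chi')\equiv j(\chi_0)$. Thus the $j(\chi)$ come from one element $a(L)\in\widehat{\mathbb Z}^\times$. By the first step, $a(L)$ is unchanged in cyclic extensions.

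▶ *Galois extensions.* Let $M/L$ be finite Galois, and put $a=a(M)$. Artin's induction theorem gives $n\cdot1=\sum n_i\operatorname{Ind}_{L_i}^L1$ with $n>0$ and each $M/L_i$ cyclic. So $a(L_i)=a$. By density, choose $\chi$ of order divisible by any given integer, with $\chi|_M$ good and all $g(\chi|_{L_i})\ne0$.

Restrict a generic datum for $\chi$ to $L_i$. Taking $x$ unramified at $T_1$, and then $x=y$, we see from (3.1) that $\mathsf g_{\chi|L_i}\neq0$. Hence
$$\mathsf g_\chi^n=\prod\mathsf g_{\chi|L_i}^{n_i}\propto\prod\mathsf f_{\chi^a|L_i}^{n_i}=\mathsf f_{\chi^a}^n .$$
Therefore $a(L)=a(M)$. ∎

Let $\Psi^a$ be the automorphism of a commutative group ring induced by $\sigma\mapsto\sigma^a$.

**Proposition 4.3.** *The element $\Psi^af_{L,S}$ divides $g_{L,S}$ in $W[[\mathfrak G_{L,S}]]$.*

*Proof.* For data as in Lemma 3.4, form $\mathsf f$ and $\mathsf g$ with the tautological character of $\mathfrak G_{L,S}$. By (4.1) and density,
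$$g_{L,S}\cdot\Psi^a\mathsf f=\Psi^af_{L,S}\cdot\mathsf g .$$
By Lemma 3.4, $\mathsf f$ can be made non-zero on any component. So $f_{L,S}$ is a non-zero-divisor. The ring is Cohen–Macaulay, so it suffices to show that $g_{L,S}/\Psi^af_{L,S}$ is integral at $\Psi^a\mathfrak p$ for each height one prime $\mathfrak p$ of $\mathbb Z_p[[\mathfrak G_{L,S}]]$.

Suppose first that the tautological character modulo $\mathfrak p$ is trivial on $G_v$ for some $v\in S$ prime to $p$. Then $p\notin\mathfrak p$, and the inertia group at $v$ becomes trivial after localisation. Since $1-\mathrm{Fr}_v$ and $1-\mathrm{Fr}_v^a$ are associates, we may remove $v$ from $S$ and use induction.

Otherwise, note that the decomposition groups above $p$ have rank at least two. So there is a point $\psi$ of $V(\mathfrak p)$, with values in a compact discrete valuation ring, to which Lemma 3.4 applies. Some coefficient of some $\mathsf f$ then lies outside $\mathfrak p$, and the displayed identity proves integrality. ∎

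### 4.2. Determination of the power map

**Proposition 4.4.** *We have $a=1$.*

*Proof.* We work over $F$. Fix a multiple $n_0$ of $p$. Choose $k\ge10$ and a Hecke character $\nu$ with $\nu((\lambda))=\prod_{\Sigma}\sigma(\lambda)^{k-1}$ for $\lambda\equiv1$ modulo its conductor $\mathfrak f$, such that:

- $\mathfrak f$ is prime to $p\mathfrak f^c$;
- $\nu$ has order divisible by $n_0$ on some inertia group at $\mathfrak f$;
- $\eta=\nu^c/\nu$ is residually non-trivial on every decomposition group above $p$.

One obtains $\nu$ by twisting an unramified character of this type. Let $S$ consist of the primes dividing $p\mathfrak f\mathfrak f^c$. Put $\chi=\eta\kappa$, and $\chi_s=\bar\nu\kappa^s$ for $s=k-1,k-4$. These characters are critical, and $g_{F,S}$ is non-zero at each of them. By Proposition 4.3, $f_{F,S}(\chi^a)\neq0$.

Let $M$ be cut out by $\nu,\nu^c,\kappa$. We use sets $T=T_1\sqcup T_0$ disjoint from $T^c$. We require $\nu(\mathrm{Fr}_w)\ne1$ for all $w\in T$, and $\eta(\mathrm{Fr}_w)=1$ exactly for $w\in T_1$. The inertia groups at $\mathfrak f\mathfrak f^c$ provide suitable cosets of $\mathcal N$.

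Let $\mathcal X$ consist of the homomorphisms unramified outside $T$ and trivial at $T_1^c$. Given $T_1$, take $T_0$ to be the union of two disjoint sets provided by Lemma 3.3(c) for $T_1\cup T_1^c$. Then the components of $x$ at $T_1$ are independent variables. By the same duality argument, each $w\in T_0$ is ramified in some $x$ which is trivial at $T_1$. We study the datum formed by $T\cup T^c$ and the homomorphisms $x^c-x$. For it we claim that
$$\mathsf g_\chi\ \text{ divides }\ \mathsf f_\chi\prod_{w\in T}x(\tau_w)^m\quad\text{for some }m.\tag{4.3}$$

▶ *The Hecke algebra.* At level $n$, a basis of $\mathcal X$ gives a character $[x]$ with values in a finite group ring $O[\Delta]$, where $O$ is finite over $W$. Let $A$ be the image of $O[\Delta]$ under all its characters $\xi$ which are ramified at every prime of $T_n$. The kernel of $O[\Delta]\to A$ is killed by $z=\prod_{w\in T}([x](\tau_w)-1)$.

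The theta series $\theta(\nu\xi)$ is an ordinary Hilbert newform of weight $k$. Its level $\mathfrak N$ is the conductor of its nebentypus $\varepsilon_\xi$. Consider the $A$-algebra generated by the Hecke operators away from $\mathfrak N$ on $\prod_\xi M_k(\mathfrak N,\varepsilon_\xi)$. Let $\mathbf H$ be its local factor through which the theta series define a map $\pi\colon\mathbf H\to A$, and put $J=\ker\pi$.

The residual representation is absolutely irreducible and distinguished at $p$. By [Wi] and [Ca], there is a representation $G_{F^+}\to\mathrm{GL}_2(\mathbf H)$ lifting $\operatorname{Ind}(\nu[x])$, with an unramified rank one subrepresentation at each prime above $p$. Modulo $J^2$ it gives a cocycle in the trace zero adjoint representation, with coefficients in $J/J^2$. On $G_F$, this cocycle has a diagonal entry $b_0\in\operatorname{Hom}(G_F,J/J^2)$ and an off-diagonal entry $b_1$ belonging to the character $\eta^{-1}[x-x^c]$.

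By ordinarity, $b_0$ is unramified at $p$ and the class of $b_1$ is trivial at $P$. At $w\in T\cup T^c$ the trace of $\tau_w$ lies in $A$, so $zb_0$ is unramified there. Thus the values of $b_0$ span a module which has boundedly many generators and is killed by $z$ times a fixed integer.

The class of $b_1$ comes from $H^1$ of the Selmer complex for $\chi[x^c-x]$ with coefficients in $J/J^2$. It is therefore given by a vector killed by the matrix of that complex. The entries of this vector span a module whose Fitting ideal contains $f(\chi[x^c-x])$.

Modulo these two submodules the cocycle is a coboundary, so all Hecke operators lie in $A$. Hence the two submodules generate $J/J^2$. Therefore
$$C_0z^mf(\chi[x^c-x])\in\operatorname{Fitt}_A(J/J^2)\subset\pi(\operatorname{Ann}J),\tag{4.4}$$
with $C_0\ne0$ and $m$ independent of $n$.

▶ *The Rankin–Selberg integral.* Let $\mathbf E$ be the product of the Eisenstein series of level one and weight $4$ with the Eisenstein series whose coefficients are $\sum_{\mathfrak d\mid\mathfrak n}\varepsilon_\xi(\mathfrak d)\mathrm N\mathfrak d^{k-5}$. By [DR], $\mathbf E$ has coefficients in $A$ after multiplication by a fixed integer and by $1-\mathrm N\mathfrak c^{k-4}\varepsilon_\xi(\mathfrak c)$, for a fixed prime $\mathfrak c$.

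By the Rankin–Selberg formula and the formula for the Petersson norm [Sh, §4], the coefficient of $\theta(\nu\xi)$ in $\mathbf E$ is
$$\frac{L(\chi_{k-1}\xi^{-1},0)\,L(\chi_{k-4}\xi^{-1},0)}{L(\chi\xi^c\xi^{-1},0)}$$
times a fixed non-zero constant, a power of $\mathrm N\mathfrak N$, and the Gauss sum of $\varepsilon_\xi$. The last two factors are units of $A$ up to a fixed constant.

If $t\in\operatorname{Ann}J$, the first Fourier coefficient of $t\mathbf E$ is $\pi(t)$ times this coefficient. So by (4.4),
$$g(\chi[x^c-x])\ \text{ divides }\ z^{m+1}f(\chi[x^c-x])\,\Pi_n\quad\text{in }O[\Delta].$$
Here $\Pi_n$ is the product of a fixed constant, Euler factors at fixed primes, and the two elements $g_{F,S\cup T_n}(\chi_s[x]^{-1})$. Its limit has non-zero constant term, because $\chi_s(\mathrm{Fr}_w)=\nu(\mathrm{Fr}_w)^{-1}\ne1$. Passing to the limit and taking initial forms proves (4.3).

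▶ *Choice of $T_1$.* Let $(b_i)$ and $(b_i^*)$ be bases of the Selmer group of $\chi$ and of its dual, with no auxiliary primes. These classes and their complex conjugates belong to four distinct characters, $\eta^{\mp1}$ and $\eta^{\pm1}\kappa$. By Lemma 3.3(a), we can choose a non-empty $T_1$ such that
$$\Big(\sum_{u\in T_1\cup T_1^c}\pm\,b_i^*(\mathrm{Fr}_u)b_j(\mathrm{Fr}_u)\Big)_{ij}$$
is invertible, the sign being $+$ on $T_1$ and $-$ on $T_1^c$.

Let $l$ be the system of local components of $x^c-x$, where $x(\mathrm{Fr}_w)=1$ and $x(\tau_w)=\varepsilon$ on $T_1$. Then $H(l)=0$ for small $\varepsilon\neq0$. Otherwise a limit of normalised classes would, by reciprocity, lie in the kernel of this matrix. We also have $H(l)=0$ for $\chi^a$, because $f_{F,S}(\chi^a)\neq0$.

Now add one more prime $w$ to $T_1$, with arbitrary Frobenius $\sigma$ in the permitted coset, and then choose $T_0$. The forms $\mathsf f_\chi$ and $\mathsf f_{\chi^a}$ are non-zero, have the same degree, and depend only on the components at $T_1$. By Proposition 4.3, $\mathsf f_{\chi^a}$ divides $\mathsf g_\chi$. It is prime to every $x(\tau_v)$: for $v\in T_1$ by (3.1), and for $v\in T_0$ by the choice of $T_0$. So (4.3) gives $\mathsf f_\chi\propto\mathsf f_{\chi^a}$.

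▶ *Conclusion.* Write both forms as in Lemma 3.3(d), using the same variable at $v$ and $v^c$. Fix an earlier prime $v_1\in T_1$. The polynomial determines
$$\sum_{v\in\{v_1,v_1^c\}}\ \sum_{u\in\{w,w^c\}}R_{uv}R_{vu}=\sum_{v\in\{v_1,v_1^c\}}\big(\pm b_v(\sigma)b_v^*(\sigma)\pm b_v(\sigma^c)b_v^*(\sigma^c)\big).$$
Indeed, in the corresponding $4\times4$ block, this is the product of the traces of the two diagonal blocks minus the coefficient of $z_{v_1}z_w$. Hence this function of $\sigma$ is the same for $\chi$ and $\chi^a$.

For $\chi$, its quadratic part is a non-degenerate form in eight independent homomorphisms on $\mathcal N$. So these homomorphisms lie in the span of the eight belonging to $\chi^a$. By Lemma 3.3(a),
$$\eta\kappa\in\{\eta^{\pm a}\kappa^a,\ \eta^{\pm a}\kappa^{1-a}\}.$$
Multiplying by the complex conjugate shows that the $p$-component of $a$ is $1$. Restricting to inertia at $\mathfrak f$ gives $a\equiv\pm1\pmod{n_0}$, and the sign is $+$ because $p\mid n_0$. Since $n_0$ was arbitrary, $a=1$. ∎

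**Theorem 4.5.** *For every $L$ there is a unit $u_L\in W[[G_L^{\rm ab}]]^\times$ such that $g_{L,S}=u_Lf_{L,S}$ for all $S$.*

*Proof.* By Propositions 4.3 and 4.4 the quotients are integral. By the Euler relations they are compatible as $S$ varies. By (4.2), $\prod_ju_L(\chi^j)$ is a unit for every good $\chi$, so $u_L(\chi)$ is a unit. Every residual character lifts to a good one. ∎

## 5. Gluing the $p$-adic Hecke $L$-functions

### 5.1. The non-commutative main conjecture

By Brauer's theorem and the induction relations, there is a homomorphism $u$ from the group of virtual Artin characters of $G_F$ to $\mathbb C_p^\times$ with $u(\operatorname{Ind}_L^F\chi)=u_L(\chi)$.

Let $\psi$ be a character of $G_L$ of order prime to $p$. For a $p$-extension $L'/L$, let $u_{L'}^\psi$ be the twist of $u_{L'}$ by $\psi$, projected to the pro-$p$ part of $G_{L'}^{\rm ab}$.

**Proposition 5.1.** *In the situation of §2.4, for every finite $Q$-stable $p$-quotient $B$ of $G_{L'}^{\rm ab}$,*
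$$u^\psi_{L'}\equiv\varphi\,\mathrm{ver}(u^\psi_{L''})\pmod{\operatorname{tr}_QW[B]}.$$

*Proof.* Twisting by $\psi$ respects congruences of this shape, since $\psi\circ\mathrm{ver}=\psi^p=\varphi\psi$. The measures $g$ satisfy Proposition 2.5. The elements $f$ and the factors at $\mathfrak c$ come from matrices, so they satisfy the same congruence with constant $1$, by Lemma A.1.

Apply Lemma 3.4 over $L$ to the character $\bar\psi(1+X_0)^y$, with values in $\mathbb F_q[[X_0]]$, and add $y$ to the resulting datum. Then $f_S(\psi,X)$ is non-zero modulo $p$.

Let $\mathcal R=W[B]^Q/\operatorname{tr}_QW[B]$, an Artinian local ring. Push the congruences for $S\cup T_n$ forward along this datum and pass to the limit. In $\mathcal R[[X]]$ we obtain
$$\big(u^\psi_{L'}\mp c\,\varphi\,\mathrm{ver}\,u^\psi_{L''}\big)\,f'=0,$$
where $f'$ is the series for $L'$, including the factor at $\mathfrak c$. Modulo the maximal ideal of $\mathcal R$, the series $f'$ is the $p^k$-th power of the series for $L$, which is non-zero. So $f'$ is a non-zero-divisor. Cancel it and put $X=0$.

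It remains to see that $\pm c\equiv1$ modulo $p^k$. Compare the augmentation of our congruence with Lemma A.1, applied to the image of $u_L^\psi$ in $W[Q]$. ∎

For a unit $x$ of a group ring, write $\operatorname{Det}x$ for the function $\rho\mapsto\det\rho(x)$.

**Proposition 5.2.** *There is $x\in W[[\mathcal G]]^\times$ with $\operatorname{Det}x=u$ on the Artin representations of $\mathcal G$.*

*Proof.* Let $G$ be a finite quotient of $\mathcal G$. Let $H=H_0\times H_p$ be a $p$-elementary subgroup of $G$. Then $W[H]=\prod_\psi W[H_p]$, where $\psi$ runs over the characters of $H_0$. By Proposition 5.1 and Theorem A.2, $u\circ\operatorname{Ind}_H^G$ lies in $\operatorname{Det}W[H]^\times$.

By [Se, §12.6], there is an integer $m$ prime to $p$ such that $m\cdot1$ is an integral combination of characters $\operatorname{Ind}_H^G\theta$. Here $H$ is as above and $\theta$ is realised over $W$. Twisting by $\theta$ turns a unit into an invertible matrix, and an invertible matrix over a semilocal ring has the $\operatorname{Det}$ of a unit. Hence $u^m\in\operatorname{Det}W[G]^\times$.

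The kernel of the decomposition map is generated by elements $\operatorname{Ind}(\chi-\chi')$ with congruent linear characters $\chi,\chi'$ [De, 1.8]. So the reduction of $u$ depends only on Brauer characters. After dividing by a determinant, we may assume that $u$ takes values in principal units. Then $u^m\in\operatorname{Det}(1+\operatorname{rad}W[G])$. Extracting an $m$-th root gives $u\in\operatorname{Det}W[G]^\times$.

Finally, consider the solutions of $\operatorname{Det}x\equiv u$ in $(W/p^n)[G]^\times$. They form a non-empty coset of a closed subgroup of an algebraic group over $\overline{\mathbb F}_p$. Their images under the transition maps are closed, so they stabilise. The countable inverse limit over $G$ and $n$ is therefore non-empty. ∎

*Proof of Theorem A.* We may enlarge $F_\infty$ to contain $F_{\max}$. Put $\Theta=\operatorname{diag}(x,1,\dots,1)\Phi_{S,\mathcal G}$. Then (1) holds. By Theorem 4.5, the abelianised determinant of $\Theta$ over the open subgroup fixing $L$ is the image of $g_{L,S}$.

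Write $\rho=\sum n_i\operatorname{Ind}_{L_i}^F\chi_i$, and let $\mathbf t$ be the tautological character of $\Gamma_{\max}$. Then
$$\det(\rho\otimes\eta\mathbf t)(\Theta)=\prod_ig_{L_i,S}(\chi_i\eta\mathbf t)^{n_i}.$$
Collect the Euler factors at the primes of $S$ not above $p$. Their product is the Euler factor of $\rho\otimes\eta\mathbf t$.

For non-central $\eta$, the remaining factors are non-zero at $\mathbf t=1$. Indeed, non-central critical Hecke $L$-values do not vanish. A vanishing Euler factor at $\bar P$ would require weight $0$ and some $\beta_\sigma=0$. One at $P$ would require weight $2$ and some $\alpha_\sigma=1$. Neither happens for a critical type. So we may put $\mathbf t=1$, and Theorem 2.2 gives (2).

For central $\eta$, the same specialisation is legitimate whenever the factors with $n_i<0$ are non-zero. ∎

### 5.2. Integrality of the $p$-adic Artin $L$-function

*Proof of Theorem B.* Apply Theorem A to the compositum of $F_{\max}$ and the field cut out by $\rho$. Put $\Lambda=\mathcal O[[\Gamma_{\max}]]$. The element $\det(\rho\otimes\mathbf t)(\Theta)$ is non-zero by interpolation. So it generates the characteristic ideal of $H^2$ of the Selmer complex specialised at $\rho\otimes\mathbf t$.

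Let $\mathcal A$ be the discrete $\Lambda$-adic module attached to $A$ in [HO, §4.1]. Poitou–Tate duality gives an exact sequence
$$0\to H^0(F,\mathcal A)\to\bigoplus_{v\in S'}H^0(F_v,\mathcal A)\to(H^2)^\vee\to\mathrm{Sel}^{\rm str}_{A,\Sigma}(F_{\max})\to0 .$$
The duals of $H^0(F,\mathcal A)$ and of $H^0(F_v,\mathcal A)$ for $v\in\bar P$ are pseudo-null, since the decomposition groups in $\Gamma_{\max}$ have rank at least two. For $v\nmid p$, the dual of $H^0(F_v,\mathcal A)$ has characteristic element
$$E_v=\det(1-\mathbf t(\mathrm{Fr}_v)\mathrm{Fr}_v\mid\rho^{I_v}).$$
The duals of the strict Selmer group and of the Selmer group are pseudo-isomorphic [HO, Lemma 4.9]. Hence
$$L_p(\rho)=\det(\rho\otimes\mathbf t)(\Theta)\prod_{v\in S,\ v\nmid p}E_v^{-1}$$
generates the characteristic ideal of the dual Selmer group. In particular it is integral. The interpolation formula follows from the last paragraphs of the proof of Theorem A, and uniqueness follows from density. ∎

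## Appendix A. Cyclic congruences and determinants of units

Let $H$ be a profinite group and $H'$ an open normal subgroup with $Q=H/H'$ cyclic of order $p^k>1$. Let $H''/H'=C$ have order $p$. A family of elements $v_K\in W[[K^{\rm ab}]]$, indexed by open subgroups, satisfies the *cyclic congruence* for $(H,H')$ if
$$v_{H'}\equiv\varphi\,\mathrm{ver}(v_{H''})\pmod{\operatorname{tr}_QW[B]}$$
for every finite $Q$-stable quotient $B$ of $H'^{\rm ab}$. The following is a form of Wall's congruence (compare [RW]).

**Lemma A.1.** *The determinants of the restrictions of scalars of a square matrix $\Phi$ over $W[[H]]$ satisfy the cyclic congruence.*

*Proof.* Work in a finite quotient and modulo a large power of $p$. Write $1-\Phi$ as a sum of matrices with one non-zero entry, equal to a Teichmüller element times a group element. We prove the congruence for $1-s(1-\Phi)$, with $\varphi(s)=s^p$, and then put $s=1$.

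Amitsur's identity expresses $\det(1-\sum a_i)$ as the product of $\det(1-w)$ over the Lyndon words $w$ in the $a_i$. The congruence is multiplicative. So it suffices to treat $1-\tau h$, with $h\in H$ and $\varphi(\tau)=\tau^p$.

Let $d$ be the order of $h$ in $Q$. If $d>1$, both sides equal $\prod_{q\in Q/\langle h\rangle}(1-\tau^d(h^d)^q)$. If $d=1$, expand $\prod_{q\in Q}(1-\tau h^q)$ over the subsets of $Q$. The subsets that are not $C$-stable form free orbits and contribute a trace. The others give the right side. ∎

**Theorem A.2.** *Let $G$ be the Galois group of the maximal pro-$p$ extension of a number field. Let $u$ be a homomorphism from its group of virtual Artin characters to $\mathbb C_p^\times$. Suppose that for each open $H\subset G$ there is $u_H\in W[[H^{\rm ab}]]^\times$ with $u(\operatorname{Ind}\chi)=\chi(u_H)$, and that all cyclic congruences hold. Then on each finite quotient $\bar G$, the function $u$ lies in $\operatorname{Det}W[\bar G]^\times$.*

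*Proof.* We use two facts from class field theory. First, $G$ is torsion-free, being of finite cohomological dimension [NSW, Chapters VIII and X]. Second, if $H'\subset H$ has index $p$, then $(H'^{\rm ab})^H=\mathrm{ver}(H^{\rm ab})$. This holds because the absolute Galois group has strict cohomological $p$-dimension two [NSW, (3.6.4)].

The image of $\mathrm{ver}(h)$ in $H^{\rm ab}$ is $h^p$. Hence:

$(*)$ *If $g\in H'$ is not in the Frattini subgroup of $H$, its image in $H'^{\rm ab}$ is not fixed by $H/H'$.*

Apply $(*)$ along a chain of index $p$ subgroups descending to $\langle g\rangle$. It shows that such a $g$ has centraliser $\langle g\rangle$ in $H$.

Dividing by a Teichmüller constant, we may assume that $u$ takes values in principal units. Extend $\log u$ linearly to a functional $\mu$ on locally constant class functions. For a $\mathbb Z_p$-valued class function $h$ on an open subgroup $H$, put
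$$\mu_H(h)=\mu(\operatorname{Ind}_H^Gh),\qquad\lambda_H(h)=\mu_H(h)-p^{-1}\varphi\,\mu_H(\Psi h),\qquad\Psi h(g)=h(g^p).$$
These numbers lie in $W[1/p]$. For a determinant, $\lambda$ is the Oliver–Taylor integral logarithm. We show that $\lambda_G(h)\in W$ for every $h$. This is standard when $h$ factors through the abelianisation. All arguments below apply equally to open subgroups of $G$.

Let $\xi\colon G\to\mathbb Z/p^{k+1}$ be a surjection, with $k\ge0$. Put $G_k=\xi^{-1}(p^k\mathbb Z/p^{k+1})$ and $X=\xi^{-1}(p^k)$. Call $(H,h)$ *elementary* if $H$ is open and $h$ is an $H$-invariant function on $(H\cap G_k)^{\rm ab}$, supported on $X$ and extended by zero to $H$.

▶ *Step 1: the functions induced from elementary pairs span the class functions supported on $X$.* By Mackey's formula their span is a ring, and it contains $1_X$. It suffices to show that this ring separates conjugacy classes modulo $p$. For then every characteristic function is congruent to some $h$ in the ring, and it equals $\lim h^{p^n}\in\mathbb Z_p[h]$.

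Let $g,g'\in X$ be non-conjugate, and let $Z$ be the centraliser of $g$. By $(*)$, $Z\cap G_k=\langle g\rangle$. By compactness, choose an open normal subgroup $U\subset\ker\xi$ such that $gU$ contains no conjugate of $g'$, and such that $g^x\in gU$ implies $x\in G_kZ$. Put $H=ZU$ and $H'=H\cap G_k=\langle g\rangle U$.

Suppose that $g^x\in H'$ has the same image as $g$ in $H'^{\rm ab}$. Modulo $Z$ we may assume $x\in G_k$. Applying $(*)$ along a chain from $G_k$ to $H'$ gives $x\in H'$. Now let $h$ be the characteristic function of a small $H$-stable neighbourhood of $g$ in $H'^{\rm ab}$. Then $\operatorname{Ind}h$ equals $1$ at $g$ and $0$ at $g'$.

▶ *Step 2: induction preserves integrality.* If $k=0$, elementary functions factor through abelianisations, and $\Psi$ kills every function supported on $X$. By Step 1, $\mu$ is therefore integral on functions supported outside a subgroup of index $p$. For such a subgroup $H$ and any class function $h$ on $H$,
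$$\Psi\operatorname{Ind}h-\operatorname{Ind}\Psi h=p\,h(g^p)1_{G\setminus H}(g).$$
So $\lambda_G(\operatorname{Ind}h)\equiv\lambda_H(h)$ modulo $W$. By transitivity this holds for every open $H$.

▶ *Step 3: $\lambda_H(h)$ is integral for elementary $(H,h)$.* Let $H'=H\cap G_k$ have index $p^r$ in $H$. We may assume $r\geq1$. The function $\Psi h$ is supported on $H''$, where it equals $h\circ\mathrm{ver}$. Hence
$$\lambda_H(h)=p^{-r}\int h\,d\log w,\qquad w=u_{H'}/\varphi\,\mathrm{ver}(u_{H''}).$$

Choose a quotient $B$ through which $h$ and $\xi/p^k$ factor. By hypothesis, $w=1+t$ with $t$ a trace in $W[B]$. Lift $t$ to a trace $\tilde t$ in the group ring of $B\times_{\mathbb Z/p}\mathbb Z$. Let $\partial$ be the derivation that multiplies by the degree in $\mathbb Z$. Then $\partial(\tilde t^n/n)=\tilde t^{n-1}\partial\tilde t$ is an integral trace. So the components of $\tilde t^n/n$ of degree prime to $p$ are integral traces. The function $h$ sees only those components, and it takes traces into $p^rW$. This proves the step.

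▶ *Step 4: localisation.* Let $g\ne1$. It lies outside the Frattini subgroup of some open subgroup. So its centraliser contains $\langle g\rangle$ as a central subgroup of finite index. Being torsion-free, the centraliser is $\langle\gamma\rangle\cong\mathbb Z_p$, with $g=\gamma^{p^k}$ for some $k$.

Choose an open subgroup $H\ni\gamma$ and $\xi\colon H\to\mathbb Z/p^{k+1}$ with $\xi(\gamma)=1$. By compactness, $g$ has an $H$-invariant open and closed neighbourhood in $\xi^{-1}(p^k)$ which is disjoint from its conjugates by $G\setminus H$. A class function supported on the conjugates of this neighbourhood is induced from a function supported on $\xi^{-1}(p^k)$. By Steps 1–3, $\lambda_G$ is integral on it. Every class function is a constant plus finitely many such functions. So $\lambda_G$ is integral.

▶ *Step 5: removal of the logarithm.* Let $\mathfrak a=\ker(W[\bar G]\to W[\bar G^{\rm ab}])$. Taylor's theorem, proved for such coefficient rings in [CPT, §3], says that the integral logarithm maps $1+\mathfrak a$ onto the image of $\mathfrak a$ in the free $W$-module on the conjugacy classes of $\bar G$.

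Divide $u$ first by the determinant of a lift of $u_G$, and then by the determinant of a suitable element of $1+\mathfrak a$. We may then assume that $u$ is trivial on $\bar G^{\rm ab}$ and that $\lambda=0$ on $\bar G$. By Lemma A.1 the congruences persist. Since $\Psi^nh$ is constant for large $n$, we get $\mu=0$.

Thus, for each subgroup $H\subset\bar G$, the unit $u_H\in W[H^{\rm ab}]$ has $p$-power order. By Higman's theorem it is a group element. If $u_H=1$ and $H'\subset H$ has index $p$, the congruence shows that the coefficient of $1$ in $u_{H'}$ is a unit. Hence $u_{H'}=1$. By induction all the $u_H$ are trivial, and so is $u$. ∎
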